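\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pp}{\partial}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[One-component Liouville theorems]{Liouville theorems for the stationary 3D Navier-Stokes equations under conditions on only one component of the velocity field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Liouville theorems for smooth solutions of the stationary three-dimensional Navier-Stokes equations that vanish at infinity, assuming a rate of decay for a single component of the velocity. If one component is $O(|x|^{-1})$, which is the scale-invariant rate, then the solution is zero. Neither smallness nor a bound on the Dirichlet integral is required. If the Dirichlet integral is finite, as in Leray's problem, the same conclusion holds when one component belongs to $L^q$ for some $q<(7+\sqrt{65})/4\approx3.77$, or is $O(|x|^{-a})$ for some $a>3/4$. The previous one-component threshold was weak-$L^{3/2}$.
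\end{abstract}

\maketitle

%--------------------------------------------------------------------
\section{Introduction}\label{intro}

A Liouville theorem for a viscous fluid asserts that a steady motion cannot be sustained in the whole space when no force acts and the fluid is at rest at infinity. For an incompressible fluid the equations are
\begin{subequations}\label{NSE}
\begin{align}
-\Delta u+(u\cdot\nabla)u+\nabla p&=0\quad\text{in }\R^3,\label{NSE1}\\
\dv u&=0\quad\text{in }\R^3,\label{NSE2}\\
u(x)&\to0\quad\text{as }|x|\to\infty,\label{NSE3}
\end{align}
\end{subequations}
where $u=(u_1,u_2,u_3)$ is the velocity, $p$ is the pressure, and the viscosity has been scaled to one. The steady flows constructed by Leray \cite{Leray} also have a finite Dirichlet integral,
\begin{equation}\label{Dir}
\int_{\R^3}|\nabla u|^2\,dx<\infty .
\end{equation}
Whether \eqref{NSE} and \eqref{Dir} force $u\equiv0$ is known as Leray's Liouville problem, see \cite[Section X.9]{Galdi}. The answer is affirmative in the plane \cite{GW,KNSS}, and for axisymmetric flows without swirl \cite{KNSS,KPR}. In general it is open. The difficulty is that \eqref{Dir} yields only $u\in L^6$, which does not rule out a flux of energy coming in from infinity.

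The classical sufficient condition is $u\in L^{9/2}(\R^3)$, due to Galdi \cite{Galdi}. It corresponds to a decay faster than $|x|^{-2/3}$. It was refined by a logarithm in \cite{CW16}, and extended to small weak-$L^{9/2}$ norms in \cite{KTW}. Other conditions were found in \cite{Chae14,Seregin,SW,Tsai}, and anisotropic ones in \cite{Chae23}. These results place a hypothesis on all three components of the velocity.

For the evolution problem there is a large literature showing that one component can control the whole flow, see, e.g., \cite{KZ,CT,CZ,CW21}. The goal there is a condition on $u_3$ that is invariant under the scaling $u\mapsto\lambda u(\lambda x,\lambda^2t)$. The stationary form of this question is whether a solution of \eqref{NSE} must vanish when
\begin{equation}\label{critical}
u_3\in L^3(\R^3),\qquad\text{or}\qquad |u_3(x)|\le \frac{C}{|x|}.
\end{equation}
The closest result known to us is the recent work of Liu and Luo \cite{LL}. Under \eqref{Dir}, they obtain $u\equiv0$ from a weak-$L^4$ hypothesis on the two components $u_1,u_2$, and also from a weak-$L^{3/2}$ hypothesis on $u_3$ alone. The latter corresponds to the decay $|x|^{-2}$, a full power faster than \eqref{critical}.

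The present work shares its one-component theme with the data assimilation algorithm of Farhat, Lunasin and Titi \cite{FLT}, which recovers a two-dimensional flow from measurements of one velocity component. They use incompressibility and integration by parts to rearrange the nonlinear terms so that each one carries a factor of the measured component. The other factors are then paid for by the viscous dissipation. A similar structure appears here in the pressure. By \eqref{NSE2}, the third equation of \eqref{NSE1} reads
\begin{equation}\label{key}
-\pp_3p=\dv(u_3u)-\Delta u_3,
\end{equation}
and each term on the right contains $u_3$. Thus, where $u_3$ is small, a region of low pressure has to extend a long way in the vertical direction. A tall region of low pressure is expensive in dissipation, so it cannot be deep. Finally, the maximum principle for the head pressure gives $|u|^2\le-2p$, and the decay of the pressure is passed on to all the components. This gives a better bound in \eqref{key}, and the argument can be repeated.

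Several of these ingredients are borrowed. The maximum principle for the head pressure goes back to Gilbarg and Weinberger \cite{GW}, and was used for the three-dimensional problem in \cite{Chae14,KPR}. The vertical derivative of the pressure plays a central role in the regularity criteria of Cao and Titi \cite{CT}, as does the vertical vorticity in \cite{CZ}. Test functions that are thin in the vertical direction were used by Chae and Wolf \cite{CW21}. What appears to be new is the estimate of the supremum of the pressure along vertical lines, and its iteration.

We will consider two kinds of hypotheses. The first is an integrability condition,
\begin{equation}\label{typeI}
u_3\in L^q(\R^3)\quad\text{for some }q\geq1,
\end{equation}
and the second is a pointwise condition,
\begin{equation}\label{typeII}
|u_3(x)|\le C(1+|x|)^{-a}\quad\text{for some }a>0\text{ and all }x\in\R^3 .
\end{equation}
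We refer to them as conditions of type I and type II. Since \eqref{NSE} is invariant under rotations, $u_3$ can be replaced by $u\cdot e$ for any fixed unit vector $e$.

In the setting of Leray's problem, we show that $u\equiv0$ if \eqref{typeI} holds with $q<(7+\sqrt{65})/4$ (Theorem \ref{thI}), or if \eqref{typeII} holds with $a>3/4$ (Theorem \ref{thII}). This answers both forms of the question \eqref{critical}, and goes beyond the scale-invariant exponents. We also show that, for the second condition in \eqref{critical}, the assumption \eqref{Dir} can be removed altogether (Theorem \ref{thIII}). We know of no earlier one-component Liouville theorem for \eqref{NSE} without a bound on the Dirichlet integral. We do not settle Leray's problem itself. Our exponents also stop short of the values $9/2$ and $2/3$ that are available when all three components are controlled, and we do not claim that they are sharp.

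Section \ref{pre} contains the notation and some elementary estimates. Conditions of type I and type II are treated in sections \ref{secI} and \ref{secII}, respectively. A standard interior estimate is proved in Appendix A.

%--------------------------------------------------------------------
\section{Preliminaries}\label{pre}

In what follows, $(u,p)$ is a smooth solution of \eqref{NSE}. We write $x=(x_h,z)$ with $x_h\in\R^2$, and $u=(u_h,u_3)$. The subscript $h$ also marks horizontal differential operators. The ball of radius $\rho$ centered at $x$ is $B_\rho(x)$, and $B_\rho=B_\rho(0)$. The letter $C$ denotes positive constants that may depend on the solution and on the exponents, but not on the points or the length scales involved. We set
\[
\omega=\curl u,\qquad P=-p,\qquad \Pi=\tfrac12|u|^2+p .
\]

The following identities are direct consequences of \eqref{NSE1} and \eqref{NSE2}:
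\begin{subequations}
\begin{align}
\Delta P&=\sum_{i,j}\pp_iu_j\,\pp_ju_i=\sum_{i,j}\pp_i\pp_j(u_iu_j),\label{lapP}\\
\pp_zP&=\dv(u_3u)-\Delta u_3,\label{dzP}\\
u\cdot\nabla\omega_3-\Delta\omega_3&=\dv(u_3\omega),\label{vort}\\
\Delta\Pi-u\cdot\nabla\Pi&=|\omega|^2 .\label{head}
\end{align}
\end{subequations}
Taking the inner product of \eqref{NSE1} with $\varphi u$, where $\varphi\in C_c^\infty(\R^3)$, we also have
\begin{equation}\label{energy}
\int|\nabla u|^2\varphi\,dx=\frac12\int|u|^2\Delta\varphi\,dx+\int\Pi\,u\cdot\nabla\varphi\,dx .
\end{equation}
The last integral does not change if a constant is added to $\Pi$.

The next proposition is standard. Its proof is included in Appendix A.

\begin{proposition}\label{bounds}
The functions $u$ and $\nabla p$, and all their derivatives, are bounded on $\R^3$ and tend to zero at infinity.
\end{proposition}

For a function $f$ on $\R^3$ and $1\le r\le\infty$, we define functions on $\R^2$ by
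\[
[f]_r(x_h)=\norm{f(x_h,\cdot)}_{L^r(\R)},\qquad f^*=[f]_\infty .
\]
For a nonnegative function $g$ on $\R^2$ and $R>0$, we set
\[
A_Rg(x_h)=R^{-2}\int_{|y_h-x_h|\le2R}g(y_h)\,dy_h .
\]
Young's inequality gives
\begin{equation}\label{young}
\norm{A_Rg}_{L^{1/\sigma}(\R^2)}\le CR^{2\sigma-2\tau}\norm{g}_{L^{1/\tau}(\R^2)},\qquad0\le\sigma\le\tau\le1,
\end{equation}
where $L^{1/0}$ means $L^\infty$. If $k$ is supported in $\overline{B_{2R}}$ and $|k|\le R^{-3}$, then Minkowski's inequality and a direct estimate give
\begin{equation}\label{mink}
[k*f]_r\le CA_R[f]_r,\qquad (k*f)^*\le R^{-1}A_R[f]_1 .
\end{equation}

We will use a dyadic decomposition with compactly supported kernels. Fix a radial function $K\in C_c^\infty(B_1)$ with $K\ge0$, $K>0$ on $\overline{B_{1/2}}$ and $\int K=1$. Let $K_R(x)=R^{-3}K(x/R)$. The function $K_1-K_2$ is radial and has mean zero. By Newton's theorem, $K_1-K_2=\Delta G$ for a smooth function $G$ supported in $\overline{B_2}$. With $G_R(x)=R^{-3}G(x/R)$, we define
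\begin{equation}\label{PR}
P_R=(K_R-K_{2R})*P=R^2\,G_R*\Delta P .
\end{equation}
The index of $P_R$ always runs over the integer powers of $2$. From \eqref{lapP} and the equation $\nabla P=\dv(u\otimes u)-\Delta u$, after moving the derivatives onto the kernels, we get
\begin{equation}\label{crude}
\norm{P_R}_{L^\infty}\le C,\qquad \norm{\nabla (K_R*P)}_{L^\infty}\le CR^{-1},\qquad R\ge1 .
\end{equation}

\begin{lemma}\label{normal}
Suppose that
\begin{equation}\label{summable}
\sum_{R\ge1}\norm{P_R}_{L^\infty}<\infty .
\end{equation}
Then, after a constant is added to $p$, the function $P$ tends to zero at infinity,
\begin{equation}\label{decomp}
P=\sum_RP_R,\qquad K_R*P=\sum_{R'\ge R}P_{R'}
\end{equation}
pointwise, and
\begin{equation}\label{bernoulli}
|u|^2\le2P,\qquad|\Pi|\le P .
\end{equation}
Condition \eqref{summable} is satisfied whenever \eqref{Dir} holds.
\end{lemma}

\begin{proof}
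By \eqref{summable}, the functions $K_R*P$ converge uniformly as $R\to\infty$ along powers of $2$. The limit is constant by \eqref{crude}, and we normalize it to be zero. Since $K_R*P\to P$ as $R\to0$, we obtain \eqref{decomp}. The function $P-K_1*P$ and each $P_R$ tend to zero at infinity, because $\nabla P$ does. The series in
\[
P=(P-K_1*P)+\sum_{R\ge1}P_R
\]
converges uniformly, so $P$ and $\Pi$ tend to zero at infinity. The maximum principle for \eqref{head}, applied on large balls, gives $\Pi\le0$. As $-\Pi=P-\frac12|u|^2$, this proves \eqref{bernoulli}. Finally, \eqref{lapP} and \eqref{PR} imply $\norm{P_R}_{L^\infty}\le CR^{-1}\norm{\nabla u}_{L^2}^2$, which proves the last statement.
\end{proof}

We also need an interpolation inequality on the line.

\begin{lemma}\label{line}
Let $2\le r<\infty$ and $\kappa=r/(2r-1)$. If $f\in C^1(\R)\cap L^1(\R)$ and $f'=g_1+g_2$, then
\[
\norm{f}_{L^\infty}\le3\norm{f}_{L^1}^{1-\kappa}\norm{g_1}_{L^r}^{\kappa}+3\norm{f}_{L^1}^{1/3}\norm{g_2}_{L^2}^{2/3}.
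\]
\end{lemma}

\begin{proof}
Let $m$, $m_1$, $m_2$ be positive upper bounds for $\norm{f}_{L^1}$, $\norm{g_1}_{L^r}$, $\norm{g_2}_{L^2}$. For every $z$ and every $H>0$,
\[
|f(z)|\le\frac1H\int_z^{z+H}|f|+\int_z^{z+H}|f'|\le\frac mH+H^{1-1/r}m_1+H^{1/2}m_2 .
\]
Take $H=\min\{(m/m_1)^\kappa,(m/m_2)^{2/3}\}$. Then each of the last two terms is at most $m/H$, and the inequality follows.
\end{proof}

\begin{remark}
Whenever \eqref{summable} has been verified, we take $p$ to be normalized as in Lemma \ref{normal}. In particular, $P$ is then bounded and nonnegative.
\end{remark}

%--------------------------------------------------------------------
\section{Liouville theorem with a condition of type I}\label{secI}

We first show that integrability of the single component $u_3$ implies integrability of $P^*$ on the horizontal plane. By \eqref{bernoulli}, the function $P^*$ controls the whole velocity field, uniformly in $z$.

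\begin{proposition}\label{main}
Let $(u,p)$ be a smooth solution of \eqref{NSE} that satisfies \eqref{Dir}. Suppose that $[u_3]_r\in L^s(\R^2)$ for some $2\le r,s<\infty$. Then
\begin{equation}\label{range}
P^*\in L^{1/\beta}(\R^2)\quad\text{for all}\quad0\le\beta<\min\left\{\frac23,\ \frac{1+2/s}{3-2/r}\right\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $d=[\nabla u]_2^2$. Then $d\in L^1(\R^2)$ by \eqref{Dir}, and $[\Delta P]_1\le d$ by \eqref{lapP}. Call $\beta\in[0,2/3)$ \emph{admissible} if $P^*\in L^{1/\beta}(\R^2)$. Since $P$ is bounded, $0$ is admissible, and so is every nonnegative number smaller than an admissible one. Put $\kappa=r/(2r-1)$, so that $\kappa\le2/3$, and
\[
\Psi(\beta)=\frac\kappa2\left(1+\frac2s+\beta\right).
\]
We claim that if $\beta$ is admissible, then so is every $\beta'$ with
\begin{equation}\label{step}
0<\beta'<\min\{2/3,\Psi(\beta)\}.
\end{equation}
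By \eqref{decomp} we have $P^*\le\sum_RP_R^*$, so it is enough to show that the norms $\norm{P_R^*}_{L^{1/\beta'}}$ are summable.

Consider first the scales $R<1$. From \eqref{PR} and the second inequality in \eqref{mink} we get $P_R^*\le CR\,A_Rd$, hence $\norm{P_R^*}_{L^1}\le CR$. Also, $\norm{P_R^*}_{L^\infty}\le2\norm{P}_{L^\infty}$. By interpolation,
\begin{equation}\label{small}
\norm{P_R^*}_{L^{1/\beta'}}\le CR^{\beta'},\qquad R<1 .
\end{equation}

Now let $R\ge1$. By \eqref{PR} and the first inequality in \eqref{mink},
\begin{equation}\label{e0}
[P_R]_1\le CR^2A_Rd .
\end{equation}
By \eqref{dzP}, we have $\pp_zP_R=g_1+g_2$, where
\[
g_1=\sum_j\pp_j(K_R-K_{2R})*(u_3u_j),\qquad g_2=-\sum_j\pp_j(K_R-K_{2R})*\pp_ju_3 .
\]
These kernels are bounded by $CR^{-4}$. Let $F=(P^*)^{1/2}[u_3]_r$. By \eqref{bernoulli} we have $[u_3u]_r\le\sqrt2\,F$. Therefore \eqref{mink} and the Cauchy-Schwarz inequality give
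\begin{equation}\label{e1}
[g_1]_r\le CR^{-1}A_RF,\qquad[g_2]_2\le CR^{-1}(A_Rd)^{1/2}.
\end{equation}
We apply Lemma \ref{line} on each vertical line. Using \eqref{e0} and \eqref{e1}, we obtain
\begin{equation}\label{pointwise}
P_R^*\le C\,(R^2A_Rd)^{1-\kappa}(R^{-1}A_RF)^{\kappa}+C\,(A_Rd)^{2/3}=:C\,I_1+C\,I_2 .
\end{equation}

Since $\beta$ is admissible, H\"older's inequality shows that
\[
F\in L^{1/\tau}(\R^2),\qquad\tau=\frac\beta2+\frac1s<1 .
\]
We have $\Psi(\beta)=\kappa/2+\kappa\tau\le1-\kappa+\kappa\tau$, because $\kappa\le2/3$. Thus $\theta=\beta'/(1-\kappa+\kappa\tau)$ belongs to $(0,1)$, and $\beta'=(1-\kappa)\theta+\kappa\theta\tau$. By H\"older's inequality and \eqref{young},
\begin{align}
\norm{I_1}_{L^{1/\beta'}}&\le\norm{R^2A_Rd}_{L^{1/\theta}}^{1-\kappa}\norm{R^{-1}A_RF}_{L^{1/(\theta\tau)}}^{\kappa}\notag\\
&\le CR^{2\theta(1-\kappa)}R^{\kappa(2\theta\tau-2\tau-1)}=CR^{2(\beta'-\Psi(\beta))}.\label{I1}
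\end{align}
Similarly, since $3\beta'/2<1$,
\begin{equation}\label{I2}
\norm{I_2}_{L^{1/\beta'}}=\norm{A_Rd}_{L^{2/(3\beta')}}^{2/3}\le CR^{2\beta'-4/3}.
\end{equation}
The exponents in \eqref{I1} and \eqref{I2} are negative by \eqref{step}. Together with \eqref{small}, this proves the claim.

The affine map $\Psi$ has slope $\kappa/2<1$, and its fixed point is
\[
\beta_*=\frac{\kappa(1+2/s)}{2-\kappa}=\frac{1+2/s}{3-2/r}.
\]
Let $\bar\beta$ be the supremum of the admissible numbers, and suppose that $\bar\beta<\min\{2/3,\beta_*\}$. Then $\Psi(\bar\beta)>\bar\beta$. By continuity, there is an admissible $\beta$ with $\Psi(\beta)>\bar\beta$. The claim then produces an admissible number larger than $\bar\beta$, which is a contradiction. This proves \eqref{range}.
\end{proof}

We can now pass to the limit in the energy identity. We do this on flat cylinders. Their lateral area is small, and the nonlinear flux through their top and bottom carries a factor of $u_3$.

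\begin{theorem}\label{thI}
Let $(u,p)$ be a smooth solution of \eqref{NSE} that satisfies \eqref{Dir}. If $u_3\in L^q(\R^3)$ for some $q$ with
\begin{equation}\label{qstar}
1\le q<q_*:=\frac{7+\sqrt{65}}{4},
\end{equation}
then $u\equiv0$.
\end{theorem}

\begin{proof}
Since $u$ is bounded, we may increase $q$, and we assume that $10/3<q<q_*$. Then $\beta_q=(q+2)/(3q-2)$ is smaller than $2/3$. Proposition \ref{main}, with $r=s=q$, gives $P^*\in L^{1/\beta}(\R^2)$ for every $\beta<\beta_q$. We compute
\begin{gather*}
3\beta_q-1=\frac8{3q-2},\qquad2-2\beta_q=\frac{4q-8}{3q-2},\\
2q(1-\beta_q)-2=\frac{4q^2-14q+4}{3q-2}.
\end{gather*}
The second number is smaller than the first because $q<4$. The third is smaller than the first because $2q^2-7q-2<0$, by \eqref{qstar}. We can therefore fix $\beta<\beta_q$, close to $\beta_q$, and a number $\gamma$ such that
\begin{subequations}
\begin{gather}
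2-2\beta<\gamma<3\beta-1,\label{gamma1}\\
\gamma>2q(1-\beta)-2 .\label{gamma2}
\end{gather}
\end{subequations}
Note that $0<\gamma<1$.

Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $L\ge1$, set
\[
\ell=L^\gamma,\qquad\varphi(x)=\chi(|x_h|/L)\,\chi(|z|/\ell),\qquad D=\{x_h:|x_h|\le2L\}.
\]
The identity \eqref{energy} becomes
\begin{equation}\label{J}
\int|\nabla u|^2\varphi\,dx=J_1+J_2+J_3,
\end{equation}
where
\[
J_1:=\frac12\int|u|^2\Delta\varphi\,dx,\qquad J_2:=\int\Pi\,u_h\cdot\nabla_h\varphi\,dx,\qquad J_3:=\int\Pi\,u_3\,\pp_z\varphi\,dx .
\]
Since $\ell\le L$, we have $|\Delta\varphi|\le C\ell^{-2}$. By \eqref{bernoulli} and H\"older's inequality on $D$,
\begin{equation}\label{J1}
|J_1|\le C\ell^{-1}\int_DP^*\,dx_h\le CL^{2-2\beta-\gamma}.
\end{equation}
In the same way, using $\beta<2/3$,
\begin{equation}\label{J2}
|J_2|\le C\ell L^{-1}\int_D(P^*)^{3/2}\,dx_h\le CL^{\gamma+1-3\beta}.
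\end{equation}
For the last term we use H\"older's inequality first in $z$, and then on $D$. Since $\beta+1/q<1$, we get
\begin{align}
|J_3|&\le C\ell^{-1}\int_DP^*\int_{-2\ell}^{2\ell}|u_3|\,dz\,dx_h\le C\ell^{-1/q}\int_DP^*\,[u_3]_q\,dx_h\notag\\
&\le CL^{2(1-\beta-1/q)-\gamma/q}.\label{J3}
\end{align}
The exponents in \eqref{J1} and \eqref{J2} are negative by \eqref{gamma1}, and the one in \eqref{J3} is negative by \eqref{gamma2}. Letting $L\to\infty$ in \eqref{J}, we find that $\nabla u\equiv0$. Hence $u\equiv0$, by \eqref{NSE3}.
\end{proof}

\begin{remark}
Since $15/4<q_*$, Theorem \ref{thI} applies when $u_3\in L^{15/4}(\R^3)$. As $u$ is bounded, this includes the scale-invariant classes $L^3$ and weak-$L^3$, as well as the class weak-$L^{3/2}$ of \cite{LL}. By the Sobolev inequality, it also includes the condition $\nabla u_3\in L^{5/3}(\R^3)$.
\end{remark}

%--------------------------------------------------------------------
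\section{Liouville theorems with a condition of type II}\label{secII}

We turn to the pointwise condition \eqref{typeII}. Theorem \ref{thI} already covers the range $a>3/q_*\approx0.797$. We first lower this exponent, and then remove the assumption \eqref{Dir} when $a=1$.

\subsection{Finite Dirichlet Integral}

\begin{theorem}\label{thII}
Let $(u,p)$ be a smooth solution of \eqref{NSE} that satisfies \eqref{Dir}. If \eqref{typeII} holds for some $a>3/4$, then $u\equiv0$.
\end{theorem}

\begin{proof}
We may assume that $3/4<a<5/6$. Integrating the square of \eqref{typeII} in $z$ gives
\[
[u_3]_2(x_h)\le C(1+|x_h|)^{1/2-a},
\]
so $[u_3]_2\in L^s(\R^2)$ whenever $2/s<a-1/2$. By Proposition \ref{main}, with $r=2$, we have $P^*\in L^{1/\beta}(\R^2)$ for every $\beta<(2a+1)/4$. Since $a>3/4$, the number $(2a+1)/4$ exceeds both $3/5$ and $1-a/2$. We fix such a $\beta$ with
\begin{equation}\label{betaII}
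\max\{3/5,\,1-a/2\}<\beta<2/3 .
\end{equation}
As $\beta>3/5$, there is a number $\gamma$ that satisfies \eqref{gamma1}. We use \eqref{J} with the same test function as before. The estimates \eqref{J1} and \eqref{J2} remain valid, so $J_1$ and $J_2$ tend to zero as $L\to\infty$.

On the support of $\pp_z\varphi$ we have $\ell\le|z|\le2\ell$, and therefore $|u_3|\le C(\ell+|x_h|)^{-a}$. By \eqref{bernoulli} and H\"older's inequality,
\begin{align*}
|J_3|&\le C\int_{\R^2}P^*\,(\ell+|x_h|)^{-a}\,dx_h\\
&\le C\left(\int_{\R^2}(\ell+|x_h|)^{-a/(1-\beta)}\,dx_h\right)^{1-\beta}\le C\ell^{\,2-2\beta-a}.
\end{align*}
The last integral converges, and the last exponent is negative, by \eqref{betaII}. Thus $J_3\to0$, and we conclude as before that $u\equiv0$.
\end{proof}

\subsection{Unrestricted Dirichlet Integral}

Without \eqref{Dir} we lose the estimate \eqref{e0}, and we do not know in advance that the pressure is bounded. However, when $a=1$, the integral of $|u_3|$ along a vertical segment grows only like the logarithm of its length. It is then enough to know that $P_R$ is small somewhere on each vertical segment whose length is a fixed power of $R$. We obtain this from the vorticity equation \eqref{vort}, whose source again contains $u_3$.

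\begin{theorem}\label{thIII}
Let $(u,p)$ be a smooth solution of \eqref{NSE}. If there is a constant $C_0$ such that
\begin{equation}\label{one}
|u_3(x)|\le\frac{C_0}{1+|x|}\quad\text{for all }x\in\R^3,
\end{equation}
then $u\equiv0$.
\end{theorem}

\begin{proof}
Throughout the proof, $R\ge1$ is a power of $2$. We use \eqref{energy} with $\varphi(x)=\chi(|x|/R)$, where $\chi$ is as in the proof of Theorem \ref{thI}.

\medskip
\emph{Step 1: the vertical vorticity.} We write
\[
P-(K_R*P)(0)=(P-K_1*P)+\sum_{1\le R'<R}P_{R'}+\big(K_R*P-(K_R*P)(0)\big).
\]
By Proposition \ref{bounds} and \eqref{crude}, the right-hand side is bounded by $C\log(2R)$ on $B_{2R}$. Adding the constant $(K_R*P)(0)$ to $\Pi$ in \eqref{energy}, we get
\[
\int_{B_R}|\nabla u|^2\,dx\le CR^2\log(2R).
\]
Since $\omega$ is bounded, it follows from \eqref{one} that
\[
\int_{B_{2R}\setminus B_R}|u_3\omega|^{5/2}\,dx\le CR^{-5/2}\int_{B_{2R}}|\omega|^2\,dx\le CR^{-1/2}\log(2R).
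\]
Summing over $R$, we find that $u_3\omega\in L^{5/2}(\R^3)$.

We now use a truncation argument of Stampacchia type \cite{Stampacchia}. For $\lambda>0$, let $f=\max\{|\omega_3|-\lambda,0\}$. This function is Lipschitz and compactly supported, by Proposition \ref{bounds}. We multiply \eqref{vort} by $f^4\operatorname{sgn}\omega_3$ and integrate. The transport term equals $\frac15\int u\cdot\nabla(f^5)\,dx$, which is zero. Hence
\[
\int f^3|\nabla f|^2\,dx\le\int|u_3\omega|\,f^3|\nabla f|\,dx .
\]
By the Sobolev, Cauchy-Schwarz and H\"older inequalities,
\[
\norm{f}_{L^{15}}^5\le C\int f^3|\nabla f|^2\,dx\le C\int|u_3\omega|^2f^3\,dx\le C\norm{u_3\omega}_{L^{5/2}}^2\norm{f}_{L^{15}}^3 .
\]
The constant does not depend on $\lambda$. Letting $\lambda\to0$, we obtain $\omega_3\in L^{15}(\R^3)$.

\medskip
\emph{Step 2: the Laplacian of the pressure.} Applying \eqref{landau} to $u_3$ with $\epsilon=(1+|x|)^{-1/2}$, and using \eqref{one}, we get $|\nabla u_3|\le C(1+|x|)^{-1/2}$. Thus $\nabla u_3\in L^{15}(\R^3)$. The divergence free condition gives
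\[
\Delta_hu_h=-\nabla_h\pp_zu_3+(-\pp_2\omega_3,\pp_1\omega_3).
\]
Therefore, on almost every horizontal plane, $\nabla_hu_h$ differs by a harmonic function from a combination of second order Riesz transforms of $\pp_zu_3$ and $\omega_3$. This harmonic function is the sum of a function in $L^{15}(\R^2)$ and a function that tends to zero at infinity, so it vanishes by the mean value property. The Calder\'on-Zygmund inequality on each plane, followed by integration in $z$, shows that $\nabla_hu_h\in L^{15}(\R^3)$.

By \eqref{lapP},
\[
\Delta P=\sum_{i,j\le2}\pp_iu_j\,\pp_ju_i+2\,\nabla_hu_3\cdot\pp_zu_h+(\pp_zu_3)^2 .
\]
Each term has a factor from $\nabla_hu_h$ or $\nabla u_3$, and its other factor is bounded. Hence $\Delta P\in L^{15}(\R^3)$. From \eqref{PR}, \eqref{mink} and \eqref{young} we conclude that
\begin{equation}\label{good}
[P_R]_{15}(x_h)\le CR^2\quad\text{for all }x_h\in\R^2 .
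\end{equation}

\medskip
\emph{Step 3: decay of the pressure.} Suppose that, for some $\delta\in[0,1)$,
\begin{equation}\label{morrey}
\int_{B_\rho(y)}|u|\,dx\le C\rho^{3-\delta}\quad\text{for all }y\in\R^3,\ \rho\ge1 .
\end{equation}
This is true for $\delta=0$. We claim that \eqref{morrey} implies
\begin{equation}\label{PRdecay}
\norm{P_R}_{L^\infty}\le CR^{-1-\delta}\log(2R).
\end{equation}

Fix a point $(x_h,z)$, and let $I=[z,z+R^{60}]$. By \eqref{good}, there is $z'\in I$ such that
\begin{equation}\label{goodpoint}
|P_R(x_h,z')|\le R^{-4}\,[P_R]_{15}(x_h)\le CR^{-2}.
\end{equation}
In \eqref{dzP} we move all the derivatives onto the kernel $K_R-K_{2R}$. This gives
\[
|\pp_zP_R(y)|\le CR^{-4}\int_{B_{2R}(y)}v\,|u_3|\,dx,\qquad v:=|u|+R^{-1}.
\]
Let $z_n=z+nR$ for $0\le n<R^{59}$, and let $B^n$ be the ball of radius $3R$ centered at $(x_h,z_n)$. Then
\begin{equation}\label{tube}
\int_I|\pp_zP_R(x_h,\zeta)|\,d\zeta\le CR^{-3}\sum_n\int_{B^n}v\,|u_3|\,dx .
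\end{equation}
Since $R^{-1}\le C\rho^{-\delta}$ for $1\le\rho\le8R$, the function $v$ also satisfies \eqref{morrey} for these values of $\rho$.

If $|z_n|\ge6R$, then $|u_3|\le C/|z_n|$ on $B^n$. The numbers $z_n$ are spaced by $R$, and there are $R^{59}$ of them. Thus
\begin{equation}\label{far}
\sum_{|z_n|\ge6R}\int_{B^n}v\,|u_3|\,dx\le CR^{3-\delta}\sum_{|z_n|\ge6R}\frac1{|z_n|}\le CR^{2-\delta}\log(2R).
\end{equation}
There are at most $13$ other balls. If one of them does not meet $B_R$, then $|u_3|\le C/R$ on it, and it contributes at most $CR^{2-\delta}$. If it meets $B_R$, then it lies in $B_{8R}$, and a decomposition into dyadic shells gives
\begin{equation}\label{near}
\int_{B_{8R}}v\,|u_3|\,dx\le C\sum_{1\le2^j\le8R}2^{-j}\,2^{j(3-\delta)}\le CR^{2-\delta}.
\end{equation}
The estimates \eqref{goodpoint}--\eqref{near} prove \eqref{PRdecay}.

With $\delta=0$, the bound \eqref{PRdecay} implies \eqref{summable}, so Lemma \ref{normal} applies. For any $\delta$ that satisfies \eqref{morrey}, it then follows from \eqref{decomp} and \eqref{PRdecay} that
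\[
0\le K_R*P\le CR^{-1-\delta}\log(2R).
\]
Recall that $P\ge0$ and $K>0$ on $\overline{B_{1/2}}$. Choosing $R$ with $2\rho\le R<4\rho$, we get
\[
\int_{B_\rho(y)}P\,dx\le C\rho^{2-\delta}\log(2\rho)\quad\text{for all }y\in\R^3,\ \rho\ge1 .
\]
By \eqref{bernoulli} and the Cauchy-Schwarz inequality, \eqref{morrey} now holds with $\delta$ replaced by any nonnegative number smaller than $(1+\delta)/2$. Repeating the argument finitely many times, we reach any $\delta<1$. In particular, with $\varepsilon=1/10$,
\begin{equation}\label{final}
\norm{K_R*P}_{L^\infty}\le CR^{-2+\varepsilon},\qquad\int_{B_R}P\,dx\le CR^{1+\varepsilon}.
\end{equation}

\medskip
\emph{Step 4: the energy flux.} By \eqref{energy} and \eqref{bernoulli},
\begin{equation}\label{flux}
\int_{B_R}|\nabla u|^2\,dx\le CR^{-2}\int_{B_{2R}}P\,dx+CR^{-1}\int_{B_{2R}}P^{3/2}\,dx .
\end{equation}
Since $P$ is bounded, \eqref{final} and \eqref{flux} first give
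\begin{equation}\label{growth}
\int_{B_R}|\nabla u|^2\,dx\le CR^\varepsilon .
\end{equation}
To improve this, let $\rho\ge1$ be a power of $2$, and take $R=\rho^3$. By \eqref{decomp}, we have $P-K_\rho*P=\sum_{R'<\rho}P_{R'}$, where $R'$ runs over all the powers of $2$ below $\rho$. Using \eqref{PR}, \eqref{lapP} and \eqref{growth}, we obtain
\[
\int_{B_{2R}}|P-K_\rho*P|\,dx\le C\sum_{R'<\rho}(R')^2\int_{B_{4R}}|\nabla u|^2\,dx\le C\rho^2R^\varepsilon .
\]
By \eqref{final} and the boundedness of $P$, we also have
\[
P^{3/2}\le C\rho^{-1+\varepsilon/2}\,K_\rho*P+C\,|P-K_\rho*P|,
\]
and
\[
\int_{B_{2R}}K_\rho*P\,dx\le\int_{B_{4R}}P\,dx\le CR^{1+\varepsilon}.
\]
Substituting these estimates in \eqref{flux} yields
\[
\int_{B_R}|\nabla u|^2\,dx\le C\left(R^{\varepsilon-1}+\rho^{-1+\varepsilon/2}R^\varepsilon+\rho^2R^{\varepsilon-1}\right)\le C\rho^{-1/2}.
\]
Letting $\rho\to\infty$, we find that $\nabla u\equiv0$. Hence $u\equiv0$.
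\end{proof}

\begin{remark}
Theorems \ref{thI} and \ref{thII} restrict every component of a possible counterexample to Leray's problem. If $u\not\equiv0$ satisfies \eqref{NSE} and \eqref{Dir}, then for every unit vector $e$ and every $a>3/4$,
\[
u\cdot e\notin L^{15/4}(\R^3),\qquad\limsup_{|x|\to\infty}|x|^a\,|u(x)\cdot e|=\infty .
\]
\end{remark}

%--------------------------------------------------------------------
\section{Appendix A}

Here we prove Proposition \ref{bounds}. Taking the curl of \eqref{NSE1} twice, and using $\curl\omega=-\Delta u$, we eliminate the pressure:
\begin{equation}\label{biharm}
\Delta^2u=-\curl\curl\dv(u\otimes u).
\end{equation}
Suppose that $v$ and $F_\alpha$ are smooth, and that $\Delta^2v=\sum_{|\alpha|=3}\pp^\alpha F_\alpha$ in $B_2$. Then, for every integer $k\ge0$,
\begin{equation}\label{interior}
\norm{v}_{W^{k+1,4}(B_1)}\le C_k\Big(\sum_\alpha\norm{F_\alpha}_{W^{k,4}(B_2)}+\norm{v}_{L^4(B_2)}\Big).
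\end{equation}
Indeed, multiply the $F_\alpha$ by a cut-off function equal to $1$ on $B_{3/2}$, and solve the resulting equation in $\R^3$ with the fundamental solution of $\Delta^2$. This solution obeys the required bound by the Calder\'on-Zygmund inequality. Its difference with $v$ is biharmonic in $B_{3/2}$, so all the derivatives of the difference on $B_1$ are controlled by its $L^4(B_{3/2})$ norm.

Let $N_k=\sup_x\norm{u}_{W^{k,4}(B_1(x))}$. By \eqref{NSE3}, $u$ is bounded. Hence $N_0<\infty$, and \eqref{biharm} and \eqref{interior} with $k=0$ give $N_1<\infty$. For $k\ge1$ the space $W^{k,4}(B_1)$ is an algebra, so \eqref{interior} gives
\[
N_{k+1}\le C_k(N_k^2+N_0).
\]
By induction and the Sobolev embedding, all the derivatives of $u$ are bounded.

Finally, Taylor's formula shows that, for any smooth $f$ and any $\epsilon>0$,
\begin{equation}\label{landau}
|\nabla f(x)|\le C\epsilon^{-1}\sup_{B_\epsilon(x)}|f|+C\epsilon\norm{\nabla^2f}_{L^\infty}.
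\end{equation}
Starting from \eqref{NSE3} and applying \eqref{landau} repeatedly, we see that every derivative of $u$ tends to zero at infinity. The statements on $\nabla p$ follow from \eqref{NSE1}.

%--------------------------------------------------------------------
\end{document}
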